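\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Tacnode universality for non-intersecting Brownian motions\\ with arbitrary starting and ending points}
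\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$ non-intersecting Brownian motions with arbitrary bounded starting and ending points, in a regime where the limit shape consists of two parts that touch, and the line between them stays away from the endpoints. We prove that the limiting density then has two touching square roots, and that in the double scaling limit the paths converge to the tacnode process. No regularity and no rate of convergence of the boundary data are assumed. The limit is identified as a pair of independent Airy line ensembles conditioned to avoid each other. Its Painlev\'e~II parameter $\sigma$ is determined by $F_2(\sigma)=p$, where $F_2$ is the Tracy-Widom distribution and $p$ is the limiting probability that the two groups of paths, sampled independently, do not meet. For Brownian paths this establishes the universality predicted by Delvaux, Kuijlaars and Zhang. The main step is a proof of convergence to the Airy line ensemble at the edge of a single group with arbitrary boundary data.
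\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

A large number of Brownian motions that are conditioned not to intersect fill a deterministic region in the time-space plane. Their local statistics are expected to depend only on the local geometry of that region: the Airy process should appear at a smooth boundary point, the Pearcey process at a cusp, and the tacnode process where two parts of the region are tangent.

The tacnode process was found by Adler, Ferrari and van Moerbeke \cite{AFvM} for random walks, and by Delvaux, Kuijlaars and Zhang \cite{DKZ} for Brownian motions with two starting and two ending points. In the latter model the paths fill two ellipses, and the main theorem of \cite{DKZ} gives the limiting correlation kernel at the time of tangency. Johansson \cite{Joh2} and Ferrari and Vet\H o \cite{FV} obtained the multi-time kernel, and Delvaux \cite{Del} showed that their formulas agree with that of \cite{DKZ}. The process also occurs in the double Aztec diamond \cite{AJvM} and for Brownian motions on a circle \cite{LW}. All these results use exact formulas for special boundary data. It was predicted in \cite{DKZ} that the same limit arises much more generally, when the limiting density vanishes like two touching square roots.

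Here we prove this for Brownian motions with general starting and ending points, see Theorem~\ref{thm:main}. The square root behavior is part of the conclusion, and the convergence holds for the paths themselves. One geometric condition is needed: the common tangent must stay away from the starting and ending points. Without it the prediction is false, see Remark~\ref{rem:sharp}.

The reason for universality is that in the critical regime two independent groups of paths avoid each other with a probability that stays positive. We show that the conditioning is felt only in a microscopic window, which reduces the problem to the edge of a single group. The available results on that edge do not suffice, however. Huang \cite{Hua} proved convergence to the Airy point process at one time. He assumes that the limit shape extends beyond the final time, that the terminal density is analytic and non-critical on one interval, and that the endpoints approximate their limits at an essentially optimal rate. Convergence of the paths is known for Dyson Brownian motion with general initial data \cite{HXX}, which corresponds to a single ending point. We therefore prove an edge universality theorem that has none of these restrictions, see Theorem~\ref{thm:edge}.

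\section{Statement of results}

\subsection{The model and its limit shape}

Let $x_1(t)>\dots>x_n(t)$, $0<t<1$, be non-intersecting Brownian bridges with variance $1/n$ per unit time, going from $a_1\ge\dots\ge a_n$ to $b_1\ge\dots\ge b_n$. The endpoints depend on $n$, and coinciding endpoints are understood as a limit. Our standing assumption is the following.
\begin{itemize}
\item[(A)] All $a_i,b_i$ lie in a fixed interval $[-R,R]$, and for each $t\in(0,1)$ the measure $\frac1n\sum_i\delta_{x_i(t)}$ converges weakly in probability to a non-random measure $\rho_t$.
\end{itemize}
This only serves to fix the limit shape: by \eqref{eq:linstat} and \eqref{eq:modulus} below, every bounded sequence of boundary data satisfies (A) along a subsequence. We will see that $\rho_t$ has a density $\rho_t(x)$ that is continuous on $(0,1)\times\R$.

\subsection{Tacnodes and the double scaling limit}

\begin{definition}\label{def:tacnode}
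Let $\ell$ be an affine function, $t_c\in(0,1)$ and $x_c=\ell(t_c)$. The model has a \emph{tacnode} at $(t_c,x_c)$ with tangent $\ell$ if the following hold.
\begin{itemize}
\item[(T1)] $\rho_t(\ell(t))=0$ for all $t\in(0,1)$.
\item[(T2)] For every $\ep>0$, both $(x_c-\ep,x_c)$ and $(x_c,x_c+\ep)$ have positive $\rho_{t_c}$-measure.
\item[(T3)] There are $c>0$ and $m=m(n)$ such that, for large $n$,
\[
a_{m+1}+c\le \ell(0)\le a_m-c,\qquad b_{m+1}+c\le \ell(1)\le b_m-c.
\]
\end{itemize}
\end{definition}

Let $(x_1^+,\dots,x_m^+)$ and $(x^-_{m+1},\dots,x^-_n)$ be two \emph{independent} systems of non-intersecting bridges, with the same endpoints and variance as the corresponding $x_i$. We call them the free groups. Our model is obtained by conditioning them not to meet. By the Karlin-McGregor formula this event has probability
\begin{equation}\label{eq:pn}
p_n=\frac{\det(e^{na_ib_j})_{i,j=1}^n}{\det(e^{na_ib_j})_{i,j=1}^m\,\det(e^{na_ib_j})_{i,j=m+1}^n},
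\end{equation}
extended by continuity to coinciding endpoints. The double scaling limit is defined by the single requirement that $p_n\to p\in(0,1)$. By \eqref{eq:pnF2} below, this says that the edges of the free groups are at a distance $(d+o(1))n^{-2/3}$ for some $d\in\R$, as they are in \cite{DKZ}.

\subsection{The tacnode line ensemble}

Let $\cA_1>\cA_2>\cdots$ be the stationary Airy line ensemble \cite{CH}, so that $\cA_1(\tau)$ has the GUE Tracy-Widom distribution $F_2$. For $r>0$ put
\[
\cA^r_i(\tau)=r^{-2/3}\cA_i(r^{4/3}\tau)-r^2\tau^2 .
\]
These curves are locally Brownian with variance $2$. Convergence of line ensembles always means joint convergence in law of any finite number of curves, in the topology of uniform convergence on compact sets.

If $\cA^{r_1}$ and $\widetilde\cA^{r_2}$ are independent, then it is known \cite{BL} that
\begin{equation}\label{eq:BL}
\PP\Big(\sup_{\tau\in\R}\big(\cA_1^{r_1}(\tau)+\widetilde\cA_1^{r_2}(\tau)\big)\le d\Big)
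=F_2\big((r_1^{-2}+r_2^{-2})^{-1/3}d\big).
\end{equation}

\begin{definition}\label{def:T}
Let $r_1,r_2>0$ and $s_1,s_2\in\R$. The \emph{tacnode line ensemble} $(\cT_i)_{i\in\mathbb Z}$ with these parameters consists of the curves
\[
\cT_{1-i}=\frac{2s_1}{r_1}-\cA_i^{r_1},\qquad \cT_i=\widetilde\cA_i^{r_2}-\frac{2s_2}{r_2},\qquad i\ge1,
\]
conditioned on the event that $\cT_0>\cT_1$ on all of $\R$.
\end{definition}

By \eqref{eq:BL} this event has probability $F_2(\sigma)>0$, where
\begin{equation}\label{eq:sigma}
\sigma=\frac{2s_1/r_1+2s_2/r_2}{(r_1^{-2}+r_2^{-2})^{1/3}}
=\frac{2(r_1s_2+r_2s_1)}{(r_1r_2)^{1/3}(r_1^2+r_2^2)^{1/3}} .
\end{equation}
This is exactly the argument of the Hastings-McLeod function in \cite{DKZ}. Brownian scaling and vertical translation reduce the four parameters to the form
\begin{equation}\label{eq:FVpar}
r_1=\lambda^{1/4},\quad r_2=1,\quad s_1=\tfrac12\lambda^{3/4}\Sigma,\quad s_2=\tfrac12\Sigma,\qquad \lambda>0,\ \Sigma\in\R.
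\end{equation}

\begin{proposition}\label{prop:kernel}
(Correlation kernel:) For the parameters \eqref{eq:FVpar}, the points $\cT_i(\tau)$ form the extended determinantal process with the kernel $\mathcal L_{\rm tac}^{\lambda,\Sigma}$ of \cite{FV}. For all parameters, the points $\cT_i(0)$ form the determinantal process with the kernel $K^{tacnode}(u,v;r_1,r_2,s_1,s_2)$ of \cite{DKZ}.
\end{proposition}

Proposition~\ref{prop:kernel} is proved in Section~\ref{sec:proofkernel}.

\subsection{Critical limit of the paths}

We can now state our main result.

\begin{theorem}\label{thm:main}
(Universality at a tacnode:) Assume {\rm(A)}, and suppose that the model has a tacnode at $(t_c,x_c)$ with tangent $\ell$.
\begin{enumerate}
\item[\rm(a)] There are $r_1,r_2>0$ such that
\[
\rho_{t_c}(x_c+\delta)\sim\frac{r_1}{\pi}\sqrt\delta,\qquad
\rho_{t_c}(x_c-\delta)\sim\frac{r_2}{\pi}\sqrt\delta,\qquad \text{as }\delta\downarrow0 .
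\]
\item[\rm(b)] Suppose that $p_n\to p\in(0,1)$, and choose any $s_1,s_2$ for which \eqref{eq:sigma} satisfies $F_2(\sigma)=p$. Then there are non-random times $t_n\to t_c$ and affine functions $\ell_n\to\ell$ such that the curves
\[
\tau\mapsto n^{2/3}\,(x_{m+i}-\ell_n)\big(t_n+2\tau n^{-1/3}\big),\qquad i\in\mathbb Z,
\]
converge to the tacnode line ensemble with parameters $r_1,r_2,s_1,s_2$. Their finite-dimensional distributions converge in total variation.
\item[\rm(c)] For every $p\in(0,1)$ there are $\delta_n\to0$ such that, after adding $\delta_n$ to $a_1,\dots,a_m$ and $b_1,\dots,b_m$, the hypotheses still hold with the same $\rho$, and $p_n\to p$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proofmain}. Since no rate is assumed in (A), the centering $t_n,\ell_n$ has to depend on $n$. In contrast to \cite{DKZ}, we obtain the limit of the law of the paths and make no statement about the correlation kernel for finite $n$.

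\begin{remark}\label{rem:sharp}
One cannot take $c=0$ in (T3). Consider two groups with one starting and one ending point each, whose ellipses are tangent at $t=1/2$ to the line $x=n^{-1/2}$ from above and to the line $x=-n^{-1/2}$ from below. Add to the lower group one path from $0$ to $0$. Before conditioning, this path is $n^{-1/2}\varphi(t)$ for a standard bridge $\varphi$, while the edges of the ellipses fluctuate on the smaller scale $n^{-2/3}$. Hence
\[
p_n\to\PP(|\varphi(1/2)|<1)/\PP(\varphi(1/2)>-1)\in(0,1).
\]
The limit shape consists of two tangent ellipses. But the extra path stays at a distance of order $n^{-1/2}$ from its neighbors, so the conclusion of (b) fails.

Condition (T3) also says, as in \cite{DKZ}, that no path passes from one group to the other. On the circle, such paths lead to a different limit \cite{BuL}. We do not treat that case, nor the regime $p_n\to0$.
\end{remark}

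\subsection{Additional result: edge universality}

Write $\beta(t)=\max\supp\rho_t$ for the upper edge of the limit shape.

\begin{theorem}\label{thm:edge}
(Universality at the edge:) Assume {\rm(A)}. Let $\ell$ be an affine function with $\beta\le\ell$ on $(0,1)$ and $\beta(t_c)=\ell(t_c)=:x_c$ for some $t_c\in(0,1)$, and suppose that
\begin{equation}\label{eq:strict}
\limsup_{n\to\infty}a_1<\ell(0),\qquad \limsup_{n\to\infty}b_1<\ell(1).
\end{equation}
\begin{enumerate}
\item[\rm(a)] The function $\beta$ is real analytic near $t_c$, and there is $r>0$ such that $\beta''(t_c)=-r^2/2$ and $\rho_{t_c}(x_c-\delta)\sim \frac r\pi\sqrt\delta$ as $\delta\downarrow0$.
\item[\rm(b)] On a fixed neighborhood of $t_c$ there are non-random functions $e_n$, converging to $\beta$ in $C^2$, with the following property. If $t_n\to t_c$ and $\ell_n$ is the tangent line of $e_n$ at $t_n$, then the curves
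\begin{equation}\label{eq:Ln}
L^n_i(\tau)=n^{2/3}\,(x_i-\ell_n)\big(t_n+2\tau n^{-1/3}\big),\qquad i\ge1,
\end{equation}
converge to $\cA^r$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:scaling}
By Brownian scaling, Theorem~\ref{thm:edge} holds verbatim for $m\sim\mu n$ paths of variance $1/n$, where $\mu>0$ and $\rho_t$ is normalized to have mass $\mu$. By reflection it also applies to lower edges.
\end{remark}

\begin{remark}
Suppose that a positive fraction of the paths start at $a_1$, that a positive fraction end at $b_1$, and that $a_1,b_1$ converge. By monotonicity $\beta(t)$ then exceeds the chord by at least $c\sqrt{t(1-t)}$, so \eqref{eq:strict} holds for every supporting line. This covers, for each group, the models with any fixed number of starting and ending points that each carry a positive fraction of the paths.
\end{remark}

\subsection{About the proofs}

Part~I contains the proof of Theorem~\ref{thm:edge}. Section~\ref{sec:prelim} collects the tools. The main one is that the paths at time $t$ are the eigenvalues of a GUE matrix with a random external source $Y(t)$. In Section~\ref{sec:shape} we attach a complex curve to the limit shape, as in \cite{KO,Hua}. Condition \eqref{eq:strict} is what allows us to continue this curve across $\R^2$, which gives part (a).

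Part (b) is proved in Section~\ref{sec:edge}. The difficulty is that a single eigenvalue of $Y(t_c)$ near the saddle point could change the limit, and the limit shape does not see single eigenvalues. We exclude this by comparing two large deviation bounds for $x_1(t_c)$. A saddle point analysis then gives the limit at one time, and the characterization theorem of Aggarwal and Huang \cite{AH} gives the line ensemble.

Part~II deals with the tacnode. We localize the conditioning in Section~\ref{sec:local} and finish the proofs in Section~\ref{sec:proofs}.

\part{The edge of a single group}

\section{Preliminaries}\label{sec:prelim}

We write $v=t(1-t)$, and $\HH$ for the upper half-plane. Constants $c,C>0$ do not depend on $n$. An event holds \emph{with high probability} if its probability tends to $1$. The law of the paths and the number $p_n$ are continuous in the endpoints, so after an arbitrarily small perturbation we may assume that the endpoints are distinct.

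\subsection{Gibbs property and monotonicity}

Given everything else, the top $k$ paths on a time interval are Brownian bridges conditioned to avoid each other and the floor $x_{k+1}$. This is the Gibbs property. Such bridges increase stochastically when their endpoints or their floor are raised \cite[Lemmas 2.6 and 2.7]{CH}.

If there is no floor, the conditioning involves only differences of the bridges, which are independent of their sum. The expected sum is then affine in time. Comparing with this situation on an arbitrary interval, we find that
\begin{equation}\label{eq:concave}
t\mapsto\E\big(x_1(t)+\dots+x_k(t)\big)\quad\text{is concave for every }k.
\end{equation}

\subsection{Log-concavity}

Non-intersection is a convex constraint. By Pr\'ekopa's theorem \cite{Pre}, every finite-dimensional distribution of the paths therefore has a log-concave density with respect to the corresponding Gaussian law of independent bridges. Consequently it satisfies the same concentration inequality for Lipschitz functions as that Gaussian law \cite{Led}. See \cite{Wu} for earlier uses of this fact for non-intersecting paths. For $1$-Lipschitz $\phi$ and $y>0$ we obtain
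\begin{align}
\PP\Big(\Big|\frac1n\sum_i\big(\phi(x_i(t))-\E\phi(x_i(t))\big)\Big|\ge y\Big)&\le2e^{-2n^2y^2},\label{eq:linstat}\\
\PP\big(|x_i(t)-x_i(s)-\E(x_i(t)-x_i(s))|\ge y\big)&\le2e^{-ny^2/(2|t-s|)}.\label{eq:incr}
\end{align}

\subsection{The matrix model}

Put $A=\diag(a_i)$ and $B=\diag(b_i)$. Let $U$ be a random unitary matrix with density proportional to $\exp(n\Tr AUBU^*)$ with respect to Haar measure. Let $W$ be an independent Hermitian Brownian bridge from $0$ to $0$ with $\E|W_{ij}(t)|^2=v/n$. Then the paths can be realized as the eigenvalues of
\begin{equation}\label{eq:matrix}
X(t)=Y(t)+W(t),\qquad Y(t)=A+tD,\qquad D=UBU^*-A,
\end{equation}
cf.\ \cite{Gui}. Indeed, the eigenvalues of a Hermitian Brownian motion started at $A$ are non-intersecting Brownian motions. Conditioning them to end at the points $b_i$ gives $X(1)$ the law of $UBU^*$, and given $X(1)$ the matrix path is a Brownian bridge.

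We have $\|D\|\le2R$. Weyl's inequality and the standard norm bound for Hermitian Brownian motion show that, for fixed $s$ and $\delta$,
\begin{equation}\label{eq:modulus}
\max_i\sup_{s\le t\le s+\delta}|x_i(t)-x_i(s)|\le C\sqrt\delta
\end{equation}
with high probability, where $C$ depends only on $R$. The $L^2$ norm of the left-hand side obeys the same bound.

Divide \eqref{eq:concave} by $k=\lfloor\ep n\rfloor$, and let $n\to\infty$ and then $\ep\to0$. This shows that \emph{$\beta$ is concave}.

\begin{lemma}\label{lem:outlier}
Let $\ell$ be affine, with $\beta\le\ell$, $\limsup a_1\le\ell(0)$ and $\limsup b_1\le\ell(1)$. Then for each $\eta>0$, with high probability $x_1<\ell+3\eta$ on $[0,1]$.
\end{lemma}

\begin{proof}
Let $k=\lfloor\ep n\rfloor$. By (A) on a fine grid of times and by \eqref{eq:modulus}, with high probability $x_{k+1}<\ell+\eta$ on $[0,1]$. Given such a floor, the top $k$ paths are dominated by $k$ non-intersecting bridges from $\ell(0)+2\eta$ to $\ell(1)+2\eta$ that are conditioned to stay above $\ell+\eta$. Without this last conditioning, these bridges stay within $C\sqrt\ep$ of $\ell+2\eta$ with high probability, by the $k\times k$ matrix model. It remains to choose $\ep$ with $C\sqrt\ep<\eta$.
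\end{proof}

\section{Proof of Theorem~\ref{thm:edge}(a)}\label{sec:shape}

\subsection{Subordination}

We use the Cauchy transforms
\[
G_n(t,z)=\frac1n\Tr(z-X(t))^{-1},\quad F_n(t,w)=\frac1n\Tr(w-Y(t))^{-1},\quad G(t,z)=\int\frac{d\rho_t(x)}{z-x},
\]
and we put $m_n=\E G_n$. For $z\in\HH$, Gaussian integration by parts in $W(t)$ gives
\[
(z-vm_n-Y)\,\E\big[(z-X)^{-1}\mid U\big]=I+v\,\E\big[(G_n-m_n)(z-X)^{-1}\mid U\big].
\]
Here $\Im(z-vm_n)\ge\Im z$, and $\E|G_n-m_n|\le C/(n(\Im z)^2)$ by \eqref{eq:linstat}. Multiplying by $(z-vm_n-Y)^{-1}$ and taking the trace, we get
\begin{equation}\label{eq:subord}
\E\big|F_n\big(t,z-vm_n(t,z)\big)-m_n(t,z)\big|\le C/n,
\end{equation}
uniformly for $t\in(0,1)$ and $z$ in compact subsets of $\HH$.

Put $\omega(t,z)=z-vG(t,z)$. By \eqref{eq:subord} and (A), $F_n(t,\omega(t,z))\to G(t,z)$ in probability. The functions $F_n$ are holomorphic and locally uniformly bounded on $\{(t,w)\in\C^2:\Im w>2R|\Im t|\}$. By Montel's theorem and the identity theorem, they converge there in probability, locally uniformly, to a non-random function $F$. For $t\in(0,1)$, $F(t,\cdot)$ is the Cauchy transform of a probability measure $\nu_t$ on $[-R,R]$, and
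\begin{equation}\label{eq:H}
G(t,z)=F(t,\omega(t,z)),\qquad H(t,\omega(t,z))=z,\qquad\text{where } H(t,w):=w+vF(t,w).
\end{equation}
Thus $\rho_t$ is the free convolution of $\nu_t$ with the semicircle law of variance $v$. We need the following facts about such convolutions, due to Biane \cite{Bia}.
\begin{itemize}
\item For $z\in\HH$, $\omega(t,z)$ is the only solution $w\in\HH$ of $H(t,w)=z$. It extends continuously to real $z$, and $|G|\le v^{-1/2}$.
\item $\rho_t$ has the density $\Im\omega(t,x)/(\pi v)$. The cube of this density is Lipschitz in $x$, with a constant that is bounded when $v$ is bounded away from $0$.
\item If $\partial_wH(t,w)=0$ at a point $w>\max\supp\nu_t$, then $\beta(t)=H(t,w)$.
\end{itemize}
Since $\rho_t$ is weakly continuous in $t$ by \eqref{eq:modulus}, its density is jointly continuous. Let $\Omega$ be the open subset of $(0,1)\times\R$ where the density is positive.

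\subsection{The Euler equations}

\begin{lemma}\label{lem:euler}
There is a real function $u$ on $\Omega$ such that $f=u+i\pi\rho$ is real analytic, $|f|\le Cv^{-1/2}$, and
\begin{equation}\label{eq:euler}
\partial_t\rho+\partial_x(\rho u)=0,\qquad \partial_t(\rho u)+\partial_x\Big(\rho u^2-\frac{\pi^2}3\rho^3\Big)=0
\end{equation}
in the sense of distributions on $(0,1)\times\R$, where we set $u=0$ outside $\Omega$. In particular, $\partial_tf+f\partial_xf=0$ on $\Omega$.
\end{lemma}

\begin{proof}
If $(t,x)\in\Omega$ and $w=\omega(t,x)$, then $w\in\HH$ and $\Im H(t,w)=0$. Hence $v\int|w-y|^{-2}d\nu_t(y)=1$, and so $\Re\partial_wH(t,w)>0$. By the implicit function theorem, $\omega$ is analytic near $(t,x)$.

Let $Q(t,w)$ be a subsequential limit of $\frac1n\Tr D(w-Y(t))^{-1}$ along a realization in which $F_n\to F$. Then $\partial_tF=-\partial_wQ$, and $|\Im Q|\le2R|\Im F|$ for real $t$. Differentiating \eqref{eq:H} gives
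\[
\partial_tG=-\partial_zJ,\qquad J=Q(t,\omega)+\tfrac12v'G^2,\qquad |\Im J|\le(2R+v^{-1/2})|\Im G|.
\]
Taking boundary values yields the first equation in \eqref{eq:euler}, with $\rho u=-\Im J/\pi$, together with the analyticity and the bound.

For the second equation we use the variational principle of Guionnet and Zeitouni \cite{GZ}, \cite[Theorem 2.1]{Gui}; see also \cite[Section 2]{Hua}. If the endpoints are bounded and their empirical measures converge to measures with bounded densities, then the limit shape minimizes $\iint(\rho u^2+\frac{\pi^2}{3}\rho^3)\,dx\,dt$ among the solutions of the continuity equation with these boundary values. By the Markov property this applies on every interval $[t_1,t_2]\subset(0,1)$. Push $\rho_t$ forward under $x\mapsto x+\ep\phi(t,x)$, where $\phi$ is a test function. The functional becomes
\[
\iint\Big(\rho\,\big(u+\ep(\partial_t\phi+u\partial_x\phi)\big)^2+\frac{\pi^2}3\rho^3(1+\ep\partial_x\phi)^{-2}\Big)dx\,dt .
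\]
Its derivative at $\ep=0$ vanishes, which is the second equation.
\end{proof}

The functions $\rho$, $\rho u$ and $\rho u^2$ are continuous. So the height function $h(t,x)=\rho_t([x,\infty))$ is of class $C^1$, with
\begin{equation}\label{eq:height}
\partial_xh=-\rho,\qquad\partial_th=\rho u .
\end{equation}

\subsection{A reflection lemma}

The next lemma is a special case of the reflection principle for analytic curves of Shiffman and Alexander \cite{Shi,Ale}. We include a proof of the form that we need.

\begin{lemma}\label{lem:reflect}
Let $\mathcal B$ be an open ball around $0$ in $\C^2$, with coordinates $(w,y)$. Let $V$ be a closed one-dimensional complex submanifold of $\mathcal B\setminus\R^2$ that is invariant under complex conjugation, and on which $\Im w\neq0$. Then near $0$, $V$ lies in the zero set of a holomorphic function that is not identically zero.
\end{lemma}

\begin{proof}
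Put $\Pi=w^2+y^2$. The zeros of $\Pi$ on $V$ are isolated. Otherwise $V$ would contain one of the punctured lines $y=\pm iw$ in $\mathcal B$, and these have points with real $w$. So there are a smaller ball $\mathcal B'$ and $\ep>0$ such that $|\Pi|>\ep$ on the compact set $(V\cup\R^2)\cap\partial\mathcal B'$.

Let $V'=V\cap\mathcal B'\cap\{|\Pi|<\ep\}$. If $\Pi$ were constant on a component of $V'$, the boundary of that component would lie in $\R^2$, and the maximum principle would force $\Im w=0$ on it. So this does not happen. The map $\Pi$ on $V'$ is proper over the slit disk $\{|q|<\ep\}\setminus[0,\ep)$, and hence it is a finite branched covering there. Let $P_q$ be the monic polynomial whose roots are the $w$-coordinates of the fiber over $q$, with multiplicities. Its coefficients are bounded and holomorphic in the slit disk.

Let $q$ tend to a real point $q_0$, along a sequence for which the fibers converge. The non-real limit points are exactly the points of $V'$ over $q_0$, each counted with the local degree of $\Pi$. They occur in conjugate pairs. Therefore the imaginary parts of the coefficients of $P_q$ tend to $0$, and by Schwarz reflection the coefficients are holomorphic for $|q|<\ep$. The function $P_{\Pi(w,y)}(w)$ has the required properties.
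\end{proof}

\subsection{The complex curve near the edge}

We now assume the hypotheses of Theorem~\ref{thm:edge}. Define $\Phi:\Omega\to\C^2$ by
\begin{equation}\label{eq:Phi}
\Phi(t,x)=(w,y),\qquad w=f(t,x)-\ell',\qquad y=x-\ell(t)-(t-t_c)w .
\end{equation}

\subsubsection*{Step 1: Lemma~\ref{lem:reflect} applies}

We have $\Im w=\pi\rho>0$ and
\begin{equation}\label{eq:inverse}
\Im y=-(t-t_c)\Im w .
\end{equation}
So $(t,x)$ is a smooth function of $(w,y)$, and $\Phi$ is an embedding. The vector field $\partial_t+f\partial_x$ annihilates both $w$ and $y$. Thus $dw\wedge dy$ vanishes on $\Phi(\Omega)$, which means that $\Phi(\Omega)$ is a complex curve.

Next, $y-t_cw=x-tf-\ell(0)$. By \eqref{eq:modulus} and Lemma~\ref{lem:euler}, its real part is at most $\limsup a_1-\ell(0)+C\sqrt t$ for $t\le 1/2$. By \eqref{eq:strict} this is negative and bounded away from $0$ for small $t$. The identity $y+(1-t_c)w=x+(1-t)f-\ell(1)$ plays the same role for $t$ near $1$. Hence, for a small ball $\mathcal B$ around $0$, the set $\Phi^{-1}(\mathcal B)$ is relatively compact in $(0,1)\times\R$.

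If points of this set tend to $\partial\Omega$, then $\Im w\to0$, and $\Im y\to0$ by \eqref{eq:inverse}. So $\Phi(\Omega)\cap\mathcal B$ is closed in $\mathcal B\setminus\R^2$, and its union $V$ with its complex conjugate satisfies the hypotheses of Lemma~\ref{lem:reflect}.

\subsubsection*{Step 2: the curve accumulates at the origin}

Put $\gamma(t)=\ell(t)+(t-t_c)^2$ and $M(\ep)=\max_th(t,\gamma(t)-\ep)$ for small $\ep\ge0$. Only times with $(t-t_c)^2<\ep$ give a non-zero value of $h$. The function $M$ is Lipschitz, $M(0)=0$, and $M(\ep)\ge h(t_c,x_c-\ep)>0$ for $\ep>0$. So there are $\ep_j\downarrow0$ at which $M$ is differentiable with $M'(\ep_j)>0$.

Let $t^{(j)}$ be a maximizer for $\ep_j$, and let $x^{(j)}=\gamma(t^{(j)})-\ep_j$. The function $\ep\mapsto h(t^{(j)},\gamma(t^{(j)})-\ep)$ touches $M$ from below at $\ep_j$. By \eqref{eq:height}, $\rho=M'(\ep_j)>0$ at $(t^{(j)},x^{(j)})$. Stationarity in $t$ then gives $u=\gamma'(t^{(j)})$ at this point. Since $\rho_{t_c}(x_c)=0$, we have found points of $\Omega$ with
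\begin{equation}\label{eq:seq}
t^{(j)}\to t_c,\qquad\Phi(t^{(j)},x^{(j)})\to(0,0).
\end{equation}

\subsubsection*{Step 3: a branch of the curve is a graph}

By Lemma~\ref{lem:reflect}, near $0$ the set $V$ lies in an analytic curve, which we may assume to be smooth away from $0$. One of its finitely many branches contains infinitely many of the points \eqref{eq:seq}. On this branch $w$ is not constant, so it has a Puiseux parametrization $w=\zeta^k$, $y=y(\zeta)$.

One of the sectors of opening $\pi/k$ in which $\Im w>0$ contains infinitely many of our points. The subset of this sector that is mapped into $V$ is open, and it is closed by Step 1. So the whole sector is mapped into $\Phi(\Omega)$. By \eqref{eq:inverse}, $y(\zeta)$ is real on the two boundary rays. Therefore $y(\zeta)$ is a power series in $\zeta^k$ with real coefficients. We write $y=\chi(w)$.

Thus for every small $w\in\HH$, the unique real pair $(t,x)$ with
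\begin{equation}\label{eq:chi}
x-\ell(t)=\chi(w)+(t-t_c)w
\end{equation}
belongs to $\Omega$, and $\pi\rho_t(x)=\Im w$. From \eqref{eq:inverse} and \eqref{eq:seq} we get $\chi'(0)=\lim\Im\chi(w)/\Im w=0$.

\subsubsection*{Step 4: conclusion}

We have $\rho_{t_c}=0$ on $[x_c,\infty)$. So by \eqref{eq:chi}, $\chi$ takes no value in $[0,\infty)$ at small $w\in\HH$. This excludes $\chi\equiv0$, a zero of order three or more, and a negative second derivative. Hence $\chi(w)=w^2/r^2+O(w^3)$ for some $r>0$.

For $t$ near $t_c$, the right-hand side of \eqref{eq:chi} has a non-degenerate minimum over small real $w$. Denote its value by $\tilde\beta(t)-\ell(t)$. This is an analytic function of $t$, equal to $-r^2(t-t_c)^2/4+O((t-t_c)^3)$. For $x$ slightly below $\tilde\beta(t)$, equation \eqref{eq:chi} has a solution $w\in\HH$, and $\Im w\to0$ as $x\uparrow\tilde\beta(t)$. For $t=t_c$ we have $\Im w\sim r\sqrt{x_c-x}$.

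So $\rho$ is positive just below the graph of $\tilde\beta$, and it vanishes on the graph. By \eqref{eq:height}, $h$ is constant along the graph, with value $h(t_c,x_c)=0$. Therefore $\beta=\tilde\beta$ near $t_c$, and Theorem~\ref{thm:edge}(a) follows. \qed

\section{Proof of Theorem~\ref{thm:edge}(b)}\label{sec:edge}

Put $v_c=t_c(1-t_c)$ and $\omega_c=\omega(t_c,x_c)$. Part (a) gives $G(t_c,x_c)-G(t_c,x_c+\delta)\sim r\sqrt\delta$, and so
\begin{equation}\label{eq:omega}
\omega(t_c,x_c+\delta)-\omega_c\sim v_c\,r\sqrt\delta\qquad\text{as }\delta\downarrow0 .
\end{equation}

\subsection{Large deviations of the top path}

The cheapest way for the top path to reach a high point is to leave the edge along a tangent line. This is the idea of the tangent method \cite{CS}, which was applied to Brownian line ensembles in \cite{GH}. We need only the resulting upper bound.

\begin{lemma}\label{lem:LD}
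For all sufficiently small $\delta>0$,
\[
\limsup_{n\to\infty}\frac1n\log\PP\big(x_1(t_c)\ge x_c+\delta\big)\le-\frac54\,r\delta^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $I$ be a short closed interval centered at $t_c$, on which $\kappa:=-\beta''\ge\kappa_0:=\frac12(15r/16)^2$. Let $g$ be equal to $\beta$ on $I$, and continue it to $[0,1]$ by its tangent lines. Since $\beta$ is concave and \eqref{eq:strict} holds, all tangent lines of $g$ satisfy the hypotheses of Lemma~\ref{lem:outlier} if $I$ is short enough. Fix $\eta>0$. Using finitely many of these lines, we see that $x_1<g+\eta/2$ on $[0,1]$ with high probability.

In the other direction, the mean of $\frac1n\sum_i(x_i(t)-\beta(t)+\eta)_+$ is bounded below by a positive constant for $t\in I$ and large $n$, by (A) and \eqref{eq:modulus}. So \eqref{eq:linstat} gives $\PP(x_1(t)\le\beta(t)-\eta)\le2e^{-cn^2}$ on $I$. By the Cauchy-Schwarz and Markov inequalities,
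\begin{equation}\label{eq:super}
\PP\Big(\int_I(\beta-x_1)_+\,dt>2\eta\Big)\le e^{-c'n^2}\qquad\text{for large }n.
\end{equation}

Let $x_0$ be an independent bridge of variance $1/n$ from $g(0)+\eta$ to $g(1)+\eta$. Conditioned on $x_0>x_1$ on $[0,1]$, it is the top path of a system of $n+1$ non-intersecting bridges. By monotonicity,
\begin{equation}\label{eq:ratio}
\PP\big(x_1(t_c)\ge x_c+\delta\big)\le\frac{\PP\big(x_0(t_c)\ge x_c+\delta,\ x_0>x_1\big)}{\PP(x_0>x_1)} .
\end{equation}
By the Cameron-Martin formula, $\varphi=x_0-g-\eta$ has the density $Z^{-1}\exp(-n\int_I\kappa\varphi)$ with respect to the law $\PP_0$ of a centered bridge, where $Z=e^{O(n)}$. Restricting to $\sup|\varphi|<\eta/2$, we see that the denominator is at least $\frac12Z^{-1}e^{-Cn\eta}$ for large $n$. Here and below, $C$ does not depend on $\eta$.

Put $s=\sqrt{2\delta/\kappa_0}$, and take $\delta$ so small that $I_s=[t_c-s,t_c+s]\subset I$. Outside the event in \eqref{eq:super}, the inequality $x_0>x_1$ implies $\int_I\varphi_-\le3\eta$. If moreover $\varphi(t_c)\ge\delta-\eta$, then
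\[
-\int_I\kappa\varphi\le C\eta-\kappa_0\int_{I_s}\varphi\le C'\eta-2\kappa_0s\delta+\kappa_0\int_{I_s}\big(\varphi(t_c)-\varphi(t)\big)\,dt .
\]
Under $\PP_0$ the last term is a centered Gaussian variable with variance at most $2\kappa_0^2s^3/(3n)$. So the numerator in \eqref{eq:ratio} is at most
\[
e^{-c'n^2}+Z^{-1}\exp\Big(n\big(C'\eta-2\kappa_0s\delta+\tfrac13\kappa_0^2s^3\big)\Big).
\]
Finally, $2\kappa_0s\delta-\frac13\kappa_0^2s^3=\frac43\sqrt{2\kappa_0}\,\delta^{3/2}=\frac54r\delta^{3/2}$. Letting $n\to\infty$ and then $\eta\to0$ proves the lemma.
\end{proof}

\subsection{The external source has no critical eigenvalue}

\begin{proposition}\label{prop:gap}
There is $\eta>0$ such that $\lambda_{\max}(Y(t_c))<\omega_c-\eta$ with high probability.
\end{proposition}

\begin{proof}
By \eqref{eq:omega} we can fix a small $\delta$ to which Lemma~\ref{lem:LD} applies, and then $\eta\in(0,\delta)$, such that with $x=x_c+\delta$,
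\begin{equation}\label{eq:theta}
\theta:=(\delta+\eta)\big(\omega(t_c,x)-\omega_c+2\eta\big)<\tfrac54\,v_c\,r\delta^{3/2}.
\end{equation}
Let $e$ be a unit eigenvector of $Y(t_c)$ for its largest eigenvalue $\lambda$. Let $\lambda_1\ge\dots\ge\lambda_{n-1}$ be the eigenvalues of the compression $X'$ of $X(t_c)$ to $e^\perp$. In the basis formed by $e$ and the eigenvectors of $X'$, the first column of $X(t_c)$ is $(\lambda+\xi_0,\xi_1,\dots,\xi_{n-1})$. By unitary invariance, the $\xi_i$ are independent centered Gaussian variables with $\E|\xi_i|^2=v_c/n$, complex for $i\ge1$, and they are independent of $(Y(t_c),X')$.

By interlacing and Lemma~\ref{lem:outlier}, $\lambda_1\to x_c$ and the empirical measure of $X'$ tends to $\rho_{t_c}$, both in probability. So the event
\[
|\lambda_1-x_c|<\eta,\qquad \xi_0+\sum_{i\ge2}\frac{|\xi_i|^2}{x-\lambda_i}\ge v_cG(t_c,x)-\eta,
\]
which does not involve $\xi_1$, holds with high probability. If in addition $\lambda\ge\omega_c-\eta$ and $|\xi_1|^2\ge\theta$, then the Schur complement satisfies
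\[
x-\lambda-\xi_0-\sum_{i\ge1}\frac{|\xi_i|^2}{x-\lambda_i}\le0 .
\]
In that case $x-X(t_c)$ is not positive definite, that is, $x_1(t_c)\ge x$. Since $|\xi_1|^2$ is exponentially distributed, we obtain
\[
\PP\big(x_1(t_c)\ge x\big)\ge\big(\PP(\lambda\ge\omega_c-\eta)-o(1)\big)\,e^{-n\theta/v_c}.
\]
In view of \eqref{eq:theta} and Lemma~\ref{lem:LD}, this forces $\PP(\lambda\ge\omega_c-\eta)\to0$.
\end{proof}

\subsection{The edge for finite $n$}

By Proposition~\ref{prop:gap} and the bound $\|D\|\le2R$, there is a fixed polydisk around $(t_c,\omega_c)$ on which $F_n$ is holomorphic and bounded by a constant, with high probability. By Vitali's theorem $F$ extends to this polydisk, and after shrinking it we have $F_n\to F$ uniformly, in probability. Choose events $\cG_n$ of high probability, depending only on $U$, on which the bound of Proposition~\ref{prop:gap} holds and $\sup|F_n-F|\le\ep_n$, for some non-random $\ep_n\to0$.

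From \eqref{eq:H} and \eqref{eq:omega} we find
\begin{equation}\label{eq:Hexp}
H(t_c,w)=x_c+\frac{(w-\omega_c)^2}{v_c^2r^2}+O\big((w-\omega_c)^3\big).
\end{equation}
Put $H_n=w+vF_n$. On $\cG_n$, for large $n$ and for $t$ in a fixed complex disk around $t_c$, the function $H_n(t,\cdot)$ has exactly one critical point $\omega_n(t)$ near $\omega_c$, by Rouch\'e's theorem. The critical value $\beta_n(t)$ is holomorphic in $t$. For real $t$ it is the minimum of $H_n(t,\cdot)$ on a real neighborhood of $\omega_c$. It converges uniformly to the critical value of $H(t,\cdot)$, which is $\beta(t)$. We define
\[
e_n(t)=\E[\beta_n(t)\mid\cG_n].
\]
By Cauchy's estimates, $e_n\to\beta$ in $C^2$ near $t_c$.

\begin{lemma}\label{lem:conc}
If $t_n\to t_c$, then $\E\big[\,|\beta_n(t_n)-e_n(t_n)|\ \big|\ \cG_n\big]=O(n^{-3/4})$.
\end{lemma}

\begin{proof}
Take two independent copies of $U$ conditioned on $\cG_n$, and let $\Delta(w)$ be the difference of the two functions $F_n(t_n,w)$. For small $\ep>0$ put $w_\ep=\omega_c+\ep e^{i\pi/4}$, and let $M(s)$ be the maximum of $|\Delta|$ on the disk $|w-w_\ep|\le s$. There is $s_0>0$, independent of $\ep$, with $M(s_0)\le C$.

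By \eqref{eq:Hexp}, $\Im H(t_c,w)>0$ on the disk $|w-w_\ep|\le\ep/2$. So this disk lies in $\omega(t_c,\HH)$. The maps $z\mapsto z-v(t_n)m_n(t_n,z)$ converge locally uniformly to $\omega(t_c,\cdot)$. By Hurwitz's theorem, for large $n$ they map a fixed compact subset of $\HH$ onto a set containing the disk. Hence \eqref{eq:subord} gives $\E|\Delta(w)|\le C_\ep/n$ on the disk, and the mean value property gives $\E M(\ep/4)\le C_\ep/n$.

By Hadamard's three circles theorem,
\[
M(2\ep)\le M(\ep/4)^\alpha M(s_0)^{1-\alpha},\qquad\alpha=\frac{\log(s_0/2\ep)}{\log(4s_0/\ep)} .
\]
Fix $\ep$ so small that $\alpha\ge3/4$. Then $\E M(2\ep)=O(n^{-3/4})$ by Jensen's inequality. For large $n$, both copies of $\beta_n(t_n)$ are minima of $H_n(t_n,\cdot)$ over $[\omega_c-\ep,\omega_c+\ep]$, so they differ by at most $M(2\ep)$. Averaging over the second copy proves the lemma.
\end{proof}

\subsection{Convergence at one time}

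\begin{lemma}\label{lem:onetime}
If $t_n\to t_c$, then for each $k$ the vector $\big((rn)^{2/3}(x_i(t_n)-e_n(t_n))\big)_{i\le k}$ converges in law to $(\cA_i(0))_{i\le k}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:conc} it suffices to prove this with $\beta_n$ in place of $e_n$, for an arbitrary non-random sequence $U\in\cG_n$. This is a saddle point analysis for the deformed GUE, as in \cite{Shc,CP}. We give it because $Y(t_n)$ may have many eigenvalues outside the support of $\nu_{t_c}$.

All quantities are evaluated at time $t_n$. Write the eigenvalues of $Y$ as $\omega_n-d_j$, so that $c\le d_j\le C$. Define $\psi$ by $\psi(0)=0$ and
\begin{equation}\label{eq:psi}
\psi'(\zeta)=\frac{H_n(\omega_n+\zeta)-\beta_n}{v}=\frac{\zeta^2}n\sum_{j}\frac1{d_j^2(d_j+\zeta)} ,
\end{equation}
where the second equality uses $H_n'(\omega_n)=0$. The eigenvalues of $X-\beta_n$ form a determinantal process \cite{Joh1,Shc}. Up to conjugation its kernel is
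\[
K(x,x')=\frac{n}{v(2\pi i)^2}\int d\zeta'\oint d\zeta\,
\frac{\exp\big(n\psi(\zeta')-n\psi(\zeta)+n(x\zeta-x'\zeta')/v\big)}{\zeta'-\zeta}.
\]
Here $\zeta$ encircles the points $-d_j$ counterclockwise, and $\zeta'$ runs upwards along a vertical line to the right of this contour.

From \eqref{eq:psi},
\[
\frac{d}{ds}\Re\psi(se^{i\vartheta})=\frac{s^2}n\sum_j\frac{d_j\cos3\vartheta+s\cos2\vartheta}{d_j^2\,|d_j+se^{i\vartheta}|^2}.
\]
Both cosines are negative for $\vartheta=\pm\pi/3$, and both are positive for $\vartheta=\pm4\pi/5$. So $\Re\psi\le-cs^3/(1+s)$ on the first pair of rays, and $\Re\psi\ge cs^3/(1+s)$ on the second pair. We move $\zeta'$ to the first pair and $\zeta$ to the second. This is allowed since $\psi(\zeta)\sim\zeta^2/(2v)$ at infinity.

Now substitute $(\zeta,\zeta')=vr^{2/3}n^{-1/3}(Z,Z')$ and $(x,x')=(rn)^{-2/3}(\xi,\xi')$, and indent the contours near the origin so that $\Re Z\le-1$ and $\Re Z'\ge1$. By \eqref{eq:Hexp}, $n\psi(\zeta)\to Z^3/3$ locally uniformly. For $\xi,\xi'$ bounded below, the integrand is bounded by $C\exp(-c|Z|^2-c|Z'|^2-\xi-\xi')$. So $(rn)^{-2/3}K(x,x')$ is bounded by $Ce^{-\xi-\xi'}$, and it converges to
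\[
\frac1{(2\pi i)^2}\iint\frac{e^{Z'^3/3-\xi'Z'-Z^3/3+\xi Z}}{Z'-Z}\,dZ\,dZ',
\]
which is the Airy kernel. By Hadamard's inequality the Fredholm expansions on half-lines converge, and the lemma follows.
\end{proof}

\subsection{Convergence of the line ensemble}

Let $L^n$ be as in \eqref{eq:Ln}. Apply Lemma~\ref{lem:onetime} at the times $t_n+2\tau n^{-1/3}$, and use $e_n''\to\beta''$ and $\beta''(t_c)=-r^2/2$. We find that $(L^n_i(\tau))_{i\le k}$ converges in law to $(\cA^r_i(\tau))_{i\le k}$ for every fixed $\tau$.

Next we prove tightness. By \eqref{eq:incr}, the increments of $L^n_i-\E L^n_i$ satisfy the Gaussian tail bound of a Brownian motion with variance $2$. Since $L_i^n(\tau)-L_i^n(0)$ is tight, its mean is therefore bounded in $n$ for each $\tau$. The partial sums over $i$ of these means are concave in $\tau$ by \eqref{eq:concave}. So they are uniformly Lipschitz on compact sets, and the same holds for their differences. Kolmogorov's criterion now shows that each $L_i^n$ is tight.

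Let $L$ be a subsequential limit. At each fixed time its curves are almost surely distinct. The law of bridges that avoid each other and a floor is weakly continuous in the boundary data, wherever the endpoints are distinct and lie strictly above the floor. So the Gibbs property passes to the limit, as in \cite{CH}.

We now use the main theorem of Aggarwal and Huang \cite{AH}, which after Brownian scaling reads as follows. \emph{Let $(L_i)_{i\ge1}$ be a line ensemble on $\R$ with the Brownian Gibbs property of variance $2$. Suppose that for each $\ep>0$ there is $K$ such that $\PP(|L_1(\tau)+r^2\tau^2|\le\ep\tau^2+K)\ge1-\ep$ for all $\tau$. Then $L$ has the law of $\cA^r+\Lambda$, where $\Lambda$ is a random affine function independent of $\cA^r$.}

The hypothesis holds because the law of $L_1(\tau)+r^2\tau^2$ does not depend on $\tau$. Moreover, $\cA_1^r(\tau)+\Lambda(\tau)$ has the same law as $\cA^r_1(\tau)$. So the characteristic function of $\Lambda(\tau)$ equals $1$ near the origin, and $\Lambda=0$. Hence $L$ has the law of $\cA^r$, which proves Theorem~\ref{thm:edge}(b). \qed

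\part{Two groups at a tacnode}

\section{Localization of the conditioning}\label{sec:local}

Theorem~\ref{thm:edge} describes a time window of length $O(n^{-1/3})$, whereas the two groups must avoid each other on all of $[0,1]$. A resampling argument in the style of \cite{CH} shows that no further estimates are needed.

\begin{proposition}\label{prop:local}
Let $L^n$ and $\widetilde L^n$ be independent systems of non-intersecting Brownian bridges with variance $2$, on compact intervals $I_n$ whose endpoints tend to $\pm\infty$. Suppose that they converge to $\cA^{r_1}$ and $\widetilde\cA^{r_2}$. Then, jointly with this convergence,
\[
S_n:=\sup_{I_n}\big(L_1^n+\widetilde L_1^n\big)\ \longrightarrow\ S:=\sup_{\R}\big(\cA_1^{r_1}+\widetilde\cA_1^{r_2}\big)\qquad\text{in law.}
\]
\end{proposition}

\begin{proof}
Fix $K,T>0$ and a finite set of times in $I_n\cap(T,\infty)$. Consider the event that $L_1^n(0)>-K$ and that a given time $\tau$ is the last one in this set at which $L_1^n>-K$. This event does not depend on $L_1^n$ in $(0,\tau)$. Given the event, $L_1^n$ dominates on $[0,\tau]$ a free bridge with both endpoints above $-K$. So $L_1^n(T)>-K$ with conditional probability at least $1/2$. Summing over $\tau$ and refining the set, we obtain
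\[
\PP\Big(\sup_{\tau\ge T}L_1^n(\tau)>-K\Big)\le\PP\big(L_1^n(0)\le-K\big)+2\,\PP\big(L_1^n(T)>-K\big).
\]
Since $\cA^{r_1}_1(T)\to-\infty$ in probability, it follows that
\[
\lim_{T\to\infty}\limsup_{n\to\infty}\PP\Big(\sup_{\tau\ge T}L_1^n(\tau)>-K\Big)\le\PP\big(\cA_1^{r_1}(0)\le-K\big).
\]
The left-hand side increases with $K$, and the right-hand side tends to $0$. So the left-hand side is $0$ for every $K$. The same holds for $\tau\le-T$, for $\widetilde L^n$, and, by the portmanteau theorem, for the limiting curves.

As $L_1^n(0)+\widetilde L_1^n(0)$ is tight, the suprema $S_n$ and $S$ are attained in $[-T,T]$ with probability arbitrarily close to $1$, once $T$ and then $n$ are large. The supremum over $[-T,T]$ is a continuous functional, and the proposition follows.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Proposition~\ref{prop:kernel}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

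\subsubsection*{Step 1: the limit shapes of the free groups}

Let $\rho^+_t$ and $\rho^-_t$ be the parts of $\rho_t$ above and below $\ell(t)$. We claim that these are the limit shapes of the free groups.

All densities and fluxes in \eqref{eq:euler} are continuous, and by (T1) they vanish on the line $x=\ell(t)$. So $\rho^+$ satisfies \eqref{eq:euler} by itself. Consequently its mass $\mu$ and its momentum $\int\rho^+u\,dx$ are constant, and its first moment is affine in $t$. By (T2), $0<\mu<1$. By (T3) and \eqref{eq:modulus}, for small fixed $t$ exactly $m$ paths lie above $\ell(t)$ with high probability. Hence $m/n\to\mu$, and $\frac1n\sum_{i\le m}\delta_{x_i(t)}\to\rho_t^+$ for all $t$.

By monotonicity we can couple the systems so that $x_i\ge x_i^+$ for $i\le m$. Consider
\[
\frac1n\sum_{i\le m}\E\big(x_i(t)-x_i^+(t)\big)\ge0 .
\]
The expected sum of the $x_i^+$ is affine in $t$, so every subsequential limit of this function is affine on $(0,1)$. It is also $O(\sqrt{t(1-t)})$ by \eqref{eq:modulus}. So it is zero, and the upper free group has the limit shape $\rho^+$. The lower group is treated in the same way.

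\subsubsection*{Step 2: the two edges}

By Step 1, (T2), (T3) and Remark~\ref{rem:scaling}, Theorem~\ref{thm:edge} applies to the lower edge $\beta^+$ of the upper free group and to the upper edge $\beta^-$ of the lower free group. This gives the constants $r_1,r_2$ and proves part (a).

It also gives functions $e_n^\pm\to\beta^\pm$ in $C^2$. Since $\beta^+-\beta^-$ has a non-degenerate minimum at $t_c$, the function $e_n^+-e_n^-$ has a critical point $t_n\to t_c$. The tangent lines $\ell_n^\pm$ of $e_n^\pm$ at $t_n$ are parallel, and both tend to $\ell$. Put $d_n=n^{2/3}(\ell_n^+-\ell_n^-)$ and, with $t=t_n+2\tau n^{-1/3}$,
\[
L_i^n(\tau)=n^{2/3}\big(\ell_n^+-x^+_{m+1-i}\big)(t),\qquad
\widetilde L_i^n(\tau)=n^{2/3}\big(x^-_{m+i}-\ell_n^-\big)(t).
\]
These ensembles satisfy the hypotheses of Proposition~\ref{prop:local}, and the free groups avoid each other exactly when $S_n<d_n$. Since $F_2$ is continuous, Proposition~\ref{prop:local} and \eqref{eq:BL} give
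\begin{equation}\label{eq:pnF2}
p_n=F_2\big((r_1^{-2}+r_2^{-2})^{-1/3}d_n\big)+o(1).
\end{equation}

\subsubsection*{Step 3: proof of (b)}

The function $F_2$ is strictly increasing. So if $p_n\to p=F_2(\sigma)$, then \eqref{eq:pnF2} and \eqref{eq:sigma} show that $d_n\to d:=2s_1/r_1+2s_2/r_2$. We have $\PP(S=d)=0$ and $\PP(S<d)=p>0$. By Proposition~\ref{prop:local}, the law of $(L^n,\widetilde L^n)$ given $S_n<d_n$ therefore converges to the law of $(\cA^{r_1},\widetilde\cA^{r_2})$ given $S<d$. With
\[
\ell_n=\ell_n^-+\frac{2s_2}{r_2}\,n^{-2/3},
\]
this is the asserted convergence to the ensemble of Definition~\ref{def:T}.

The finite-dimensional distributions of the rescaled paths have log-concave densities. Those of $\cT$ have densities, because those of the Airy line ensemble do. Log-concave densities that converge weakly to a density converge in $L^1$ \cite[Proposition 2]{CuS}. This gives the convergence in total variation.

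\subsubsection*{Step 4: proof of (c)}

Given $p$, choose $d$ such that the right-hand side of \eqref{eq:BL} equals $p$, and put $\delta_n=n^{-2/3}(d-d_n)$. Then $\delta_n\to0$, because $\ell_n^+-\ell_n^-\to0$. Adding $\delta_n$ to the upper endpoints translates the upper free group and replaces $d_n$ by $d$, so that $p_n\to p$. Condition (T3) still holds. Conditioning on an event whose probability is bounded below does not affect convergence in probability, so the new model has the limit shape $\rho^++\rho^-=\rho$. This finishes the proof of Theorem~\ref{thm:main}. \qed

\subsection{Proof of Proposition~\ref{prop:kernel}}\label{sec:proofkernel}

Ferrari and Vet\H o \cite{FV} consider standard non-intersecting bridges, of which $N$ start and end at $-a$ and $\lfloor\lambda N\rfloor$ start and end at $\sqrt\lambda\,a$, where $a=\sqrt N+\frac12\Sigma N^{-1/6}$. They use the coordinates $t=\frac12(1+\tau N^{-1/3})$ and $x=\frac12\xi N^{-1/6}$. They prove that the extended correlation kernel converges to $\mathcal L_{\rm tac}^{\lambda,\Sigma}$, uniformly on compact sets of positions. So the point process at any finite set of times converges to the determinantal process with this kernel.

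In the same coordinates the bridges have variance $2$, and by \cite[Theorem 3.1]{CH} the two free groups converge to $\sqrt\lambda\,\Sigma-\cA^{r_1}$ and $\widetilde\cA^{r_2}-\Sigma$, with $r_1=\lambda^{1/4}$ and $r_2=1$. As in Step 3 above, Proposition~\ref{prop:local} shows that the paths converge to $\cT$ with the parameters \eqref{eq:FVpar}. The paths are ordered, and $\cT_i(\tau)\to\mp\infty$ as $i\to\pm\infty$. So the point processes converge to that of $\cT$, which proves the first claim.

Delvaux \cite{Del} proved that at time $0$ the kernel $\mathcal L_{\rm tac}^{\lambda,\Sigma}$ equals $K^{tacnode}$ with the parameters \eqref{eq:FVpar}, up to a transposition that does not affect the process. Finally, by Definition~\ref{def:T}, the ensemble $c^{-2}\cT(c^4\,\cdot)$ has the parameters $(c^3r_1,c^3r_2,cs_1,cs_2)$, and the ensemble $\cT-2c$ has the parameters $(r_1,r_2,s_1-cr_1,s_2+cr_2)$. The kernel $K^{tacnode}$ transforms in the same way under dilations and translations \cite[Section 2.3]{DKZ}. This gives the second claim for all parameters. \qed

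\begin{thebibliography}{99}\small

\bibitem{AFvM} M. Adler, P.L. Ferrari and P. van Moerbeke, Nonintersecting random walks in the neighborhood of a symmetric tacnode, Ann. Probab. 41 (2013).

\bibitem{AJvM} M. Adler, K. Johansson and P. van Moerbeke, Double Aztec diamonds and the tacnode process, Adv. Math. 252 (2014).

\bibitem{AH} A. Aggarwal and J. Huang, Strong characterization for the Airy line ensemble, arXiv:2308.11908.

\bibitem{Ale} H. Alexander, Continuing 1-dimensional subvarieties, Math. Ann. 191 (1971).

\bibitem{BL} J. Baik and Z. Liu, Discrete Toeplitz/Hankel determinants and the width of nonintersecting processes, Int. Math. Res. Not. (2014); see also On the average of the Airy process and its time reversal, arXiv:1308.1070.

\bibitem{Bia} P. Biane, On the free convolution with a semi-circular distribution, Indiana Univ. Math. J. 46 (1997).

\bibitem{BuL} R. Buckingham and K. Liechty, The $k$-tacnode process, Probab. Theory Related Fields 175 (2019).

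\bibitem{CP} M. Capitaine and S. P\'ech\'e, Fluctuations at the edges of the spectrum of the full rank deformed GUE, Probab. Theory Related Fields 165 (2016).

\bibitem{CS} F. Colomo and A. Sportiello, Arctic curves of the six-vertex model on generic domains: the tangent method, J. Stat. Phys. 164 (2016).

\bibitem{CH} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, Invent. Math. 195 (2014).

\bibitem{CuS} M. Cule and R. Samworth, Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density, Electron. J. Stat. 4 (2010).

\bibitem{Del} S. Delvaux, The tacnode kernel: equality of Riemann-Hilbert and Airy resolvent formulas, Int. Math. Res. Not. (2018), arXiv:1211.4845.

\bibitem{DKZ} S. Delvaux, A.B.J. Kuijlaars and L. Zhang, Critical behavior of non-intersecting Brownian motions at a tacnode, Comm. Pure Appl. Math. 64 (2011), arXiv:1009.2457.

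\bibitem{FV} P.L. Ferrari and B. Vet\H o, Non-colliding Brownian bridges and the asymmetric tacnode process, Electron. J. Probab. 17 (2012), arXiv:1112.5002.

\bibitem{GH} S. Ganguly and M. Hegde, Sharp upper tail estimates and limit shapes for the KPZ equation via the tangent method, arXiv:2208.08922.

\bibitem{Gui} A. Guionnet, First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models, Comm. Math. Phys. 244 (2004).

\bibitem{GZ} A. Guionnet and O. Zeitouni, Large deviations asymptotics for spherical integrals, J. Funct. Anal. 188 (2002); Addendum, J. Funct. Anal. 216 (2004).

\bibitem{Hua} J. Huang, Edge universality for nonintersecting Brownian bridges, arXiv:2011.01752.

\bibitem{HXX} J. Huang, S. Xu and Y. Xu, Dynamical edge universality and the Airy$_\beta$ line ensemble, arXiv:2611.25364.

\bibitem{Joh1} K. Johansson, Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices, Comm. Math. Phys. 215 (2001).

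\bibitem{Joh2} K. Johansson, Non-colliding Brownian motions and the extended tacnode process, Comm. Math. Phys. 319 (2013).

\bibitem{KO} R. Kenyon and A. Okounkov, Limit shapes and the complex Burgers equation, Acta Math. 199 (2007).

\bibitem{Led} M. Ledoux, The Concentration of Measure Phenomenon, Amer. Math. Soc., 2001.

\bibitem{LW} K. Liechty and D. Wang, Nonintersecting Brownian motions on the unit circle, Ann. Probab. 44 (2016).

\bibitem{Pre} A. Pr\'ekopa, On logarithmic concave measures and functions, Acta Sci. Math. (Szeged) 34 (1973).

\bibitem{Shc} T. Shcherbina, On universality of local edge regime for the deformed Gaussian unitary ensemble, J. Stat. Phys. 143 (2011).

\bibitem{Shi} B. Shiffman, On the continuation of analytic curves, Math. Ann. 184 (1970).

\bibitem{Wu} X. Wu, Applications of optimal transport to Dyson Brownian motions and beyond, preprint (2024).

\end{thebibliography}

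\end{document}
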